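# Shelah's cube lemma requires tower-type bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shelah's cube lemma is the key step in his primitive recursive bound for the Hales–Jewett theorem. Its proof gives a tower of height $d-1$ in dimension $d$. We prove that a tower of height $(d-1)/\log_2(d+1)$ is necessary. In dimension two, which is the grid Ramsey problem of Graham, Rothschild and Spencer, we raise the lower bound from quasipolynomial to $2^{\Omega(r^{1/3})}$. The same construction shows that the multidimensional Ramsey theorem of Girão, Kronenberg and Scott needs doubly exponential bounds in general, and that the 3-uniform Ramsey number of $K_4$ versus a star is $2^{n^{\Theta(1)}}$. In contrast, we show that two exponentials suffice to canonise orderings of grids in every dimension.

## 1. Introduction

Logarithms are to base 2, and $X^{(k)}$ is the set of $k$-subsets of $X$. Put $t_0(x)=x$ and $t_{h+1}(x)=2^{t_h(x)}$. A map *separates* a pair if it takes different values on its two elements.

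Reiher, Rödl, Sales, Sames and Schacht [12] showed that Leeb's canonisation theorem for orderings of $[N]^{(k)}$ requires exactly $k$ exponentiations. We study the same question for Ramsey and canonisation theorems on products. The standard proofs lose at least one exponential per factor, and the problem is to decide when this loss is necessary.

### The cube lemma

Consider colourings $\chi_1,\dots,\chi_d$, where $\chi_i$ assigns one of $r$ colours to every tuple
$$(e_1,\dots,e_{i-1},x,e_{i+1},\dots,e_d),\qquad x\in[N],\quad e_j\in[N]^{(2)}.$$
Call this family *separating* if, for all $e_1,\dots,e_d\in[N]^{(2)}$, there is an $i$ such that
$$x\mapsto\chi_i(e_1,\dots,e_{i-1},x,e_{i+1},\dots,e_d)$$
separates $e_i$. Shelah's cube lemma [14] says that no separating family exists when $N$ is large. Let $S(d,r)$ be the least such $N$. This number is nondecreasing in $d$ and $r$, and $S(1,r)=r+1$. For $r\ge2$, Shelah's proof gives
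$$S(d,r)\le t_{d-1}(r^{C_d}).$$

The *grid Ramsey number* is $G(r)=S(2,r)$. It is the least $N$ for which every $r$-edge-colouring of $K_N\square K_N$ contains a rectangle whose opposite sides have equal colours. Graham, Rothschild and Spencer [8] asked whether $G(r)$ is polynomial, and Conlon, Fox, Lee and Sudakov [4] showed that it is not. The known bounds are
$$2^{c(\log r)^{5/2}/\sqrt{\log\log r}}<G(r)\le r^{\binom{r+1}{2}}+1.$$
The upper bound has been improved only by a factor $1-o(1)$ [9, 10]. I know of no previous lower bound beyond quasipolynomial for any fixed $d$.

**Theorem 1.** For every integer $m\ge1$ we have $G(500m^3)>2^m$. Consequently $G(r)=2^{r^{\Theta(1)}}$.

Our main result shows that the tower cannot be avoided.

**Theorem 2.** Let $d,q\ge2$ be integers, and let $h=\lceil (d-1)/\log(d+1)\rceil$. Then
$$S\bigl(d,\;q^{64d^{d+1}}\bigr)>t_h(q).$$
In particular, for fixed $d$ and large $r$,
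$$t_h(r^{c_d})\le S(d,r)\le t_{d-1}(r^{C_d}),$$
where $c_d>0$.

A bound of fixed tower height in the cube lemma would have improved Shelah's iterated-tower bound for the Hales–Jewett numbers to a tower bound (compare [4]). Theorem 2 rules this out. Each step of his recursion uses the lemma in some dimension $d$ with at least $2^{2^{d-1}}$ colours. Applying Theorem 2 in dimension $\lfloor\sqrt d\rfloor$ with $q=2$ shows that, for large $d$, this cube number exceeds a tower of height $d^{1/3}$. So the recursion has iterated-tower growth even with the optimal values of $S$.

Let $P_d(n)$ be the least $N$ such that every $d$-colouring of $([N]^{(2)})^d$ is constant on some $A_1^{(2)}\times\dots\times A_d^{(2)}$ with all $|A_i|=n$. The usual proof of the product Ramsey theorem bounds it by a tower of height $d$.

**Corollary 3.**

(a) We have $P_d(r+1)\ge S(d,r)$. Thus the product Ramsey theorem for pairs also requires a tower of height at least $(d-1)/\log(d+1)$.

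(b) For every fixed $h$ and all large $d$, we have $S(d,2)>t_h(d)$.

### Two applications of the construction

Let $R_r(d,n)$ be the least $N$ such that every $r$-edge-colouring of the Cartesian power $K_N^{\square d}$ contains a box with sides of size $n$ that is monochromatic in each direction. Girão, Kronenberg and Scott [7] proved $R_r(d,n)\le t_2(O_{r,d}(n^d))$, and the exponent of $n$ was improved in [11]. The known lower bound is singly exponential, and [7] asks whether there is a singly exponential upper bound. In general there is not.

**Theorem 4.** If $d\ge4$, $r\ge16$ and $n$ is large, then $R_r(d,n)>2^{2^{n/25}}$.

The star $S_n^{(3)}$ consists of all triples through one vertex of an $(n+1)$-set. Conlon, Fox, He, Mubayi, Suk and Verstraëte [3] proved
$$2^{c\log^2n}\le r(K_4^{(3)},S_n^{(3)})\le 2^{Cn^{2/3}\log n}.$$

**Theorem 5.** If $m\ge1$ is an integer and $n\ge2001m^6$, then $r(K_4^{(3)},S_n^{(3)})>2^m$. Hence this Ramsey number is $2^{n^{\Theta(1)}}$.

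### Canonical orderings of grids

Orderings behave differently. An *array* is an injective map $[N]^d\to\mathbb R$. It is *lex-monotone* on a box if it orders the box lexicographically, after permuting and reversing coordinates. These $d!\,2^d$ orders are the partite versions of the canonical orders in [12].

Let $L_d(n)$, introduced by Fishburn and Graham [6], be the least $N$ that guarantees a lex-monotone box with sides of size $n$. It is singly exponential for $d=2$ [2]. For $d\ge3$, the best known upper bound is $t_3(O_d(n^{d-2}))$ [1, 7]. We remove one exponential.

**Theorem 6.** For all $d,n\ge2$, we have $L_d(n)\le t_2(C_dn^{d-1}\log n)$.

### Method and scope

As in the stepping-up construction of Erdős, Hajnal and Rado [5] and its adaptation in [12], we look at the node where two branches of a binary tree split. Here the branches are transcripts of a random conversation between two coordinates. Hashing in a way that depends on the whole history is reminiscent of Schulman's tree codes [13]. The point is that the transcripts on which a given pair has not yet split form a *critical* branching process. So each pair can split at only polylogarithmically many nodes.

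Several gaps remain. We do not determine the exponent of $r$ in Theorem 1, and the two tower heights in Theorem 2 differ by a factor of about $\log d$. The particular case $R_2(2,n)$ raised in [7] is not settled. We prove no lower bound for the Hales–Jewett numbers themselves.

## 2. The construction

**Lemma 7.** Let $m\ge1$, $N=2^m$ and $R=500m^3$. There are maps $g_e,h_e:[N]\to[R]$ for $e\in[N]^{(2)}$, and a map $\tau$ from $[N]^2$ to a linearly ordered set, with the following properties.

(a) For all $e,f\in[N]^{(2)}$, either $g_e$ separates $f$ or $h_f$ separates $e$.

(b) The map $\tau$ is injective in each variable. Moreover:

- if $x\in e$ and $\tau(x,y)<\tau(x,y')$, then $g_e(y)\le g_e(y')$;
- if $y\in f$ and $\tau(x,y)<\tau(x',y)$, then $h_f(x)\le h_f(x')$.

Part (a) gives Theorem 1: take $\chi_1(x,f)=h_f(x)$ and $\chi_2(e,y)=g_e(y)$. Part (b) is used only for Theorem 4.

*Proof.* Put $T=3m+2$. For every binary word $w$ of length less than $2T$, independently choose a uniformly random function $\varphi_w:[N]\to\{0,1\}$.

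Define $\tau(x,y)\in\{0,1\}^{2T}$ one bit at a time, starting with the empty word. If the current word is $w$, append $\varphi_w(x)$ when $|w|$ is even and $\varphi_w(y)$ when $|w|$ is odd. Order these transcripts lexicographically.

*Injectivity.* Fix $x\ne x'$ and $y$. Revealing the functions in order of word length shows that $\tau(x,y)=\tau(x',y)$ with probability $2^{-T}$. The same holds with the variables exchanged. Thus $\tau$ fails to be injective in each variable with probability at most $N^32^{-T}=1/4$.

*Counting compatible words.* Call a word $w$ *even-compatible* with a pair $e$ if, for every proper prefix $u$ of $w$ of even length, the bit following $u$ in $w$ equals $\varphi_u(x)$ for both $x\in e$. Define *odd-compatible* in the same way, using prefixes of odd length.

Fix $e$, and let $Z_t$ count the even-compatible words of length $2t$. If $\varphi_w$ is constant on $e$, such a word $w$ has two even-compatible extensions of length $2t+2$. Otherwise it has none. So $(Z_t)$ is a Galton–Watson process with $Z_0=1$, in which each individual has 0 or 2 children with equal probability. The odd-compatible words of length $2t+1$ with a prescribed first bit form a process with the same law. Each pair therefore gives three such processes.

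For $a>0$,
$$\mathbb E\bigl[(1+a)^{Z_{t+1}}\mid Z_t\bigr]=(1+a+a^2/2)^{Z_t}.$$
Set $a_0=1/T$ and $a_{j+1}=a_j+a_j^2/2$. Iterating the identity gives $\mathbb E(1+1/T)^{Z_t}=1+a_t$. Since
$$\frac1{a_{j+1}}=\frac1{a_j}-\frac1{2+a_j}\ge\frac1{a_j}-\frac12,$$
we have $a_t\le2/T\le1$ for $t\le T$. By Markov's inequality,
$$\Pr(Z_t\ge2T^2)\le2(1+1/T)^{-2T^2}\le2\cdot4^{-T}.$$
Summing over all pairs, all three processes and $0\le t<T$ gives at most
$$3N^2T4^{-T}\le3N^22^{-T}\le3/8.$$

As $1/4+3/8<1$, we can fix the functions $\varphi_w$ so that $\tau$ is injective in each variable and all these generations have size less than $2T^2$. Among words of length less than $2T$, every pair then has at most $2T^3$ even-compatible words of even length and at most $4T^3$ odd-compatible words of odd length. Both numbers are at most $R$, because $T\le5m$.

*Defining the maps.* For $e=\{x,x'\}$, let $u_e(y)$ be the longest common prefix of $\tau(x,y)$ and $\tau(x',y)$. These transcripts are distinct, and their first difference must be a bit supplied by the first variable. So $u=u_e(y)$ has even length and is even-compatible with $e$, and $\varphi_u$ separates $e$.

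It follows that $u_e$ takes at most $R$ values. No value is a proper prefix of another, since no proper extension of $u$ is even-compatible with $e$. Number the values in lexicographic order, and let $g_e(y)$ be the number of $u_e(y)$.

Similarly, for $f=\{y,y'\}$, let $v_f(x)$ be the longest common prefix of $\tau(x,y)$ and $\tau(x,y')$. Its length is odd, it takes at most $R$ values, and no value is a proper prefix of another. Let $h_f(x)$ be its number in lexicographic order.

Two words, neither a prefix of the other, are ordered in the same way as any of their extensions. This proves (b).

For (a), suppose that $u_e(y)=u_e(y')=u$ and $v_f(x)=v_f(x')=v$. Then each of $u$ and $v$ is the longest common prefix of all four words
$$\tau(x,y),\quad\tau(x',y),\quad\tau(x,y'),\quad\tau(x',y').$$
So $u=v$. But $|u|$ is even and $|v|$ is odd, a contradiction. ∎

With several coordinates, write $H_{ij}^e=g_e$ for $i<j$ and $H_{ij}^e=h_e$ for $i>j$. Then for all $i\ne j$ and all pairs $e,f$,
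$$H_{ij}^e\text{ separates }f\qquad\text{or}\qquad H_{ji}^f\text{ separates }e.\tag{1}$$

## 3. Stepping up the cube lemma

The idea is to use a few of the $d$ pairs to compress all the others into a ground set of polylogarithmic size.

**Lemma 8.** Let $d\ge2$ and $k=\lfloor\log(d+1)\rfloor$, so that $1\le k<d$. If $S(d-k,r)>(500m^3)^k$, then $S(d,r^{d^k})>2^m$.

*Proof.* Take $N$ and $R$ as in Lemma 7, and fix a separating family $\psi_1,\dots,\psi_{d-k}$ with $r$ colours on the ground set $[R]^k$.

Given $J\in[d]^{(k)}$, pairs $(e_j)_{j\in J}$ and $i\notin J$, define
$$\lambda_i^J:[N]\to[R]^k,\qquad \lambda_i^J(x)=\bigl(H_{ji}^{e_j}(x)\bigr)_{j\in J}.$$
This map depends only on the pairs indexed by $J$.

We now define $\chi_i(e_1,\dots,x,\dots,e_d)$. It is a vector with one component for each $J\in[d]^{(k)}$ not containing $i$. Write $[d]\setminus J=\{i_1<\dots<i_{d-k}\}$, with $i=i_\ell$. The $J$-component is
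$$\psi_\ell\bigl(\lambda_{i_1}^J(e_{i_1}),\dots,\lambda_i^J(x),\dots,\lambda_{i_{d-k}}^J(e_{i_{d-k}})\bigr),$$
where $\lambda_i^J(x)$ is the $\ell$-th argument. If the image of one of the displayed pairs is a singleton, set the component to 1 instead. Since $i\notin J$, this definition does not use $e_i$. It uses at most $r^{d^k}$ colours.

To show that the family is separating, fix $e_1,\dots,e_d$. Draw an arc $j\to i$ if $H_{ji}^{e_j}$ separates $e_i$. By (1), this digraph contains a tournament on $[d]$.

Apply the standard greedy domination argument: repeatedly choose a vertex of largest out-degree in the remaining tournament, and delete it together with its out-neighbours. A step that starts with $u$ vertices leaves at most $(u-1)/2$, so $u+1$ is at least halved. As $(d+1)/2^k<2$, the process ends within $k$ steps. After adding arbitrary vertices if necessary, the chosen vertices form a $k$-set $J$ that sends an arc to every vertex outside $J$.

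For this $J$, every image $\lambda_i^J(e_i)$ with $i\notin J$ is a pair. Since $(\psi_\ell)$ is separating, the $J$-component of some $\chi_i$ separates $e_i$. ∎

**Proof of Theorem 2.** Put $a=64d^2$. For integers $x\ge2$ and $k\le d$,
$$\bigl(500(ax)^3\bigr)^k\le x^{d(12+3\log a)}=x^{d(30+6\log d)}\le x^a.\tag{2}$$

Let $d_0=d$. While $d_j>1$, put $k_j=\lfloor\log(d_j+1)\rfloor$ and $d_{j+1}=d_j-k_j$. The sequence ends at some $d_\ell=1$. We have $\sum k_j=d-1$ and $k_j\le\log(d+1)$, so $\ell\ge h$.

By (2) and Lemma 8 with $m=ax$,
$$S(d_{j+1},r)>x^a\quad\Longrightarrow\quad S\bigl(d_j,r^{d^{k_j}}\bigr)>(2^x)^a.$$
Start with $S(1,q^a)>q^a$ and apply this implication $\ell$ times. The result is
$$S\bigl(d,q^{ad^{d-1}}\bigr)>t_\ell(q)^a\ge t_h(q).$$
Finally, $ad^{d-1}=64d^{d+1}$. ∎

**Proof of Corollary 3.** (a) Take a separating family with $r$ colours. Colour $(e_1,\dots,e_d)$ by the least $i$ for which $\chi_i$ separates $e_i$. Suppose that $\prod_jA_j^{(2)}$ has constant colour $i$. Fixing the pairs in the other coordinates makes $\chi_i$ injective on $A_i$, so $|A_i|\le r$.

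(b) The folklore modular strategy for hat guessing gives
$$S(bd,2)\ge S(d,2^b).\tag{3}$$
To see this, take a separating family in dimension $d$ whose colours are bit vectors indexed by $\mathbb Z_b$. Divide $bd$ coordinates into groups of size $d$, also indexed by $\mathbb Z_b$. For each group $j$, choose a bit position $\beta_j$ in which one of its pairs is separated. Make this choice as a function of the pairs in that group only.

A coordinate in group $j$ computes its colour within its own group and outputs the bit in position $j-\sum_{j'\ne j}\beta_{j'}$. For $j=\sum_{j'}\beta_{j'}$, this position is $\beta_j$, so some pair is separated. This proves (3).

Given $h$, fix $d_0\ge2$ with $(d_0-1)/\log(d_0+1)\ge h$. By (3) and Theorem 2,
$$S(d,2)\ge S\bigl(d_0,2^{\lfloor d/d_0\rfloor}\bigr)>t_h(d)$$
for all large $d$. ∎

## 4. Cartesian powers of cliques

**Proof of Theorem 4.** It suffices to treat $d=4$ and $r=16$, since a colouring can ignore further coordinates.

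Let $k=\lfloor(n-2)/4\rfloor$, and take the largest $m$ with $R=500m^3\le2^{k/2}$. Then $m\ge2^{n/25}$ for large $n$. Apply Lemma 7 with $N=2^m$.

There is a function $\gamma:[R]^3\to\{0,1\}$ that is nonconstant on every box with two sides of size $k$ and one side of size 1. Indeed, for a random function, the expected number of constant boxes of this kind is
$$3R\binom Rk^2\,2^{1-k^2}\le\frac{6\cdot2^{k/2}}{(k!)^2}<1.$$

For $p\in[N]^4$ and $i<j$, write $\tau_{ij}(p)=\tau_{ji}(p)=\tau(p_i,p_j)$. Let $pp'$ be an edge in direction $i$, with $p_i<p_i'$, and put $e=\{p_i,p_i'\}$. Its colour consists of four bits:

- for each of the three indices $j\ne i$, whether $\tau_{ij}(p)<\tau_{ij}(p')$;
- the value $\gamma\bigl((H_{ij}^e(p_j))_{j\ne i}\bigr)$.

Suppose that $A_1\times\dots\times A_4$, with all $|A_i|=n$, is monochromatic in each direction. The first three bits make $\tau_{ij}$ monotone in direction $j$ on this box. By Lemma 7(b), the map $H_{ij}^e$ is weakly monotone on $A_j$ for every $e\in A_i^{(2)}$.

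Call a pair $e$ of consecutive elements of $A_i$ *$j$-poor* if $H_{ij}^e$ takes fewer than $k$ values on $A_j$. By monotonicity, $H_{ij}^e$ then separates fewer than $k$ pairs of consecutive elements of $A_j$.

Let $b_{ij}$ be the number of $j$-poor pairs in $A_i$. Applying (1) to each $j$-poor pair in $A_i$ and each $i$-poor pair in $A_j$ gives
$$b_{ij}b_{ji}\le k(b_{ij}+b_{ji}).$$
Hence $\min(b_{ij},b_{ji})\le2k$.

There are six sets $\{i,j\}$ and only four indices. So there are distinct $i,j,j'$ with $b_{ij},b_{ij'}\le2k$. As $n-1>4k$, some consecutive pair $e$ in $A_i$ is neither $j$-poor nor $j'$-poor.

Consider the edges in direction $i$ that project onto $e$. Let their coordinates $j$ and $j'$ range over $A_j\times A_{j'}$, and fix the remaining coordinate. The corresponding arguments of $\gamma$ fill a box with two sides of size at least $k$. So the fourth bit is not constant on these edges, a contradiction. ∎

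## 5. Cliques versus stars

**Proof of Theorem 5.** Use Lemma 7, and identify $[N]$ with $\{0,1\}^m$.

For a triple, let $\delta$ be the first coordinate on which it is nonconstant. Two of its vertices agree there. Call this pair $e$ the *base* of the triple, and call the third vertex $v$. Give the triple the label $(\delta,g_e(v))$ if the base has bit 0 at $\delta$, and $(\delta,h_e(v))$ otherwise.

Every 4-set contains two triples with the same base and different labels. To see this, split it at its first nonconstant coordinate.

- If the parts have sizes 2 and 2, the claim is Lemma 7(a).
- If the parts are a triple $U$ and a vertex $v$, let $e$ be the base of $U$. Then $U$ and $e\cup\{v\}$ both have base $e$, but they have different values of $\delta$.

Independently for each pair $e$, choose $\ell(e)\in[m]\times[R]$ uniformly at random. Colour a triple with base $e$ red if its label is $\ell(e)$, and blue otherwise. By the claim, there is no red $K_4^{(3)}$.

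Put $k=4m^2R+1$, so that $mk\le2001m^6\le n$. A copy of $S_n^{(3)}$ with centre $v$ has $k$ leaves that first differ from $v$ at the same coordinate. The triples formed by $v$ and two of these leaves have those two leaves as their base. They are therefore independently red, each with probability $1/(mR)$. So the probability that a blue star exists is at most
$$N^{k+1}\exp\left(-\binom k2\frac1{mR}\right)\le2^{2mk}e^{-2mk}<1.\qquad∎$$

## 6. Canonising orderings of grids

Call a box $A_1\times\dots\times A_d$ in an array *nested* if the following holds for every $k$ and all distinct $p,p'\in A_1\times\dots\times A_k$. The entries of the box with prefix $p$ are either all smaller or all larger than all its entries with prefix $p'$. Theorem 6 follows by combining the next two lemmas.

**Lemma 9.** For every $s\ge2$ there is $N\le2^{s^{C_d}}$ such that every array on $[N]^d$ contains, after a permutation of coordinates, a nested box with sides of size $s$.

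*Proof.* Put $D_0=2\cdot d!$, and for $1\le k\le d$ define
$$E_k=2s^{k+1}D_{k-1}^s,\qquad K_k=(2^{d+1}E_k)^d,\qquad D_k=2D_{k-1}^sK_k^{s^k}.$$
Let $N=K_1\cdots K_d$. Since $\log D_k=O_d(s^{k+1}\log D_{k-1})$, this $N$ has the required size.

*Choosing the order of the coordinates.* Consider a slice obtained by fixing $k-1$ coordinates, and let $b=d-k+1$ be its dimension. Divide its points, in order of their entries, into $K_k$ consecutive *blocks* of equal size. An axis-parallel line of the slice is *heavy* for a block if it contains more than $N/E_k$ points of that block. A point is *bad* in the slice if all $b$ lines through it are heavy for its own block.

If $b=1$, there are no bad points. If $b\ge2$, each block has at most $E_kN^{b-1}/K_k$ heavy lines in each direction. The Loomis–Whitney inequality states that, for $U\subseteq[N]^b$, the number $|U|^{b-1}$ is at most the product of the sizes of its $b$ projections along the coordinate directions. Applying it to each block bounds the proportion of bad points in the slice by
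$$K_k(E_k/K_k)^{b/(b-1)}=(E_k^b/K_k)^{1/(b-1)}\le2^{-d-1}.$$
Summing over the possible sets of fixed coordinates, we see that at least half the points of $[N]^d$ are bad in no slice.

For each such point, choose directions $i_1,\dots,i_d$ successively. At step $k$, take the slice through the point that fixes coordinates $i_1,\dots,i_{k-1}$. Choose a free direction $i_k$ in which the line through the point is not heavy for its block. After permuting coordinates, the points for which $i_k=k$ for all $k$ form a set $Q_0$ of density at least $1/D_0$.

*Choosing the sides.* We construct $s$-sets $A_k$ and sets $Q_k\subseteq[N]^{d-k}$ of density at least $1/D_k$ such that:

- $A_k\times Q_k\subseteq Q_{k-1}$;
- for each $p\in A_1\times\dots\times A_{k-1}$, each set $\{(p,a)\}\times Q_k$ with $a\in A_k$ lies in one block of the slice with prefix $p$, and these $s$ blocks are distinct.

Here $[N]^0$ is a single point. These properties make the final box nested.

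At step $k$, choose $a_1,\dots,a_s\in[N]$ and $z\in[N]^{d-k}$ independently and uniformly. By convexity, all the $(a_i,z)$ lie in $Q_{k-1}$ with probability at least $D_{k-1}^{-s}$.

Fix $p$ and $i\ne j$. If $(a_i,z)\in Q_{k-1}$, then $(p,a_i,z)\in Q_0$. The conditional probability that $(p,a_j,z)$ lies in the same block is then at most $1/E_k$. There are at most $s^{k+1}$ choices of $(p,i,j)$. So with probability at least $D_{k-1}^{-s}/2$, all the $(a_i,z)$ lie in $Q_{k-1}$ and no such coincidence occurs.

Fix $a_1,\dots,a_s$ for which at least this proportion of the points $z$ succeed. These elements are necessarily distinct, and we let them form $A_k$. There are at most $K_k^{s^k}$ possible lists of the blocks containing the points $(p,a_i,z)$. Let $Q_k$ consist of the successful $z$ with the most frequent list. Its density is at least $1/D_k$. ∎

**Lemma 10.** A nested $d$-dimensional box with sides of size $s\ge n^{C_dn^{d-1}}$ contains a lex-monotone box with sides of size $n$.

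*Proof.* Define
$$\eta_0=1,\qquad\theta_k=2^{-k-1}\eta_k,\qquad\eta_{k+1}=\theta_k(\theta_k/n^2)^n.$$
Then $\log(1/\eta_k)=O_d(n^k\log n)$, so we may assume $s\ge n^2/\theta_{d-1}$.

We prove the following by induction on $k\le d$. In a nested $k$-dimensional box with sides of size $s$, at least a proportion $\eta_k$ of the subboxes with sides of size $n$ are lex-monotone with the coordinates in their given order. The case $k=0$ is trivial.

In dimension $k+1$, the $s$ slices obtained by fixing the first coordinate are nested. Let $\Gamma$ be a uniformly random subbox in the last $k$ coordinates, with sides of size $n$. For a fixed vector of $k$ signs, let $X_\Gamma$ be the set of $x$ for which $\{x\}\times\Gamma$ is lex-monotone with these signs and the given coordinate order.

By induction, some sign vector gives $\mathbb E|X_\Gamma|\ge2^{-k}\eta_ks=2\theta_ks$. Hence $|X_\Gamma|\ge\theta_ks\ge n^2$ with probability at least $\theta_k$.

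Nestedness orders the slices linearly by their entries. By the Erdős–Szekeres theorem, any $n^2$ slices include $n$ on which this order is monotone in the first coordinate. By double counting, whenever $|X_\Gamma|\ge\theta_ks$, the set $X_\Gamma$ has at least
$$\binom{|X_\Gamma|}{n}\Big/\binom{n^2}{n}\ge(\theta_ks/n^2)^n$$
monotone $n$-subsets $A$. Each resulting box $A\times\Gamma$ is lex-monotone. Since $\binom sn\le s^n$, these boxes make up a proportion at least $\eta_{k+1}$ of all subboxes. ∎
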